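# The last birational extremal contraction from a smooth fourfold, and boundedness in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine exactly which threefolds are contracted to a point by a birational Mori contraction from a smooth fourfold. Contrary to a conjecture, the exceptional divisor can be nonnormal. This happens for exactly one germ, the blow-up of the symplectic singularity $\mathcal Y(5)$. We also prove that the fibres of all Mori contractions from smooth $n$-folds form a bounded family.

## 0. Introduction

We work over $\mathbb C$. Mori [M] showed that the extremal contractions of smooth threefolds fit into a short list. One wants the corresponding list in dimension four, and a finiteness theorem in every dimension. For birational contractions of a smooth fourfold there are four cases.

Small contractions were determined by Kawamata [K]. Contractions of a divisor to a surface were described by Andreatta and Wiśniewski [AW]. For a divisor contracted to a curve, Takagi [T] showed that one blows up a smooth curve and obtains a family of planes or quadrics over it.

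The remaining case is a divisor contracted to a point. Beltrametti [Be] listed the candidates, some of them nonnormal, and Fujita [F2] excluded many of the nonnormal ones. Two problems were left, as recorded in [AM, Remark 4.1.4]. One is to decide which singular normal candidates exist. The other is the conjecture that the exceptional divisor is always normal. We settle both. The conjecture is false, and it has exactly one counterexample.

As in [AM], we classify locally over the base. A *point contraction of type $(\lambda,\mu)$* is a projective birational morphism $f:X\to Y$ from a smooth fourfold to a normal affine variety such that:

- the exceptional locus is a prime divisor $E$, and $f(E)$ is a point $o$;
- $-K_X\sim\lambda L$ and $-E\sim\mu L$ for an $f$-ample line bundle $L$ and positive integers $\lambda,\mu$.

Every contraction of an extremal ray that sends a divisor to a point is of this form near $o$.

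Let $W_7\subset\mathbb P^8$ be the projection of the scroll $S(1,1,5)\subset\mathbb P^9$ from a general point in the span of the quadric surface $S(1,1)$. It has degree 7 and is singular along a plane. Let $\mathcal Y(5)\subset\mathbb A^9$ be the isolated symplectic singularity of [BBF+], whose equations are recalled in Theorem 1.5.

**Main Theorem.**

1. *For a point contraction of type $(\lambda,\mu)$, the pair $(E,L|_E)$ is one of the following.*
   - (a) *$\lambda+\mu=4$ and it is $(\mathbb P^3,\mathcal O(1))$.*
   - (b) *$\lambda+\mu=3$ and it is a quadric of rank 4 or 5 in $\mathbb P^4$.*
   - (c) *$\lambda=\mu=1$ and it is a del Pezzo threefold with at most isolated hypersurface singularities.*
   - (d) *$\lambda=\mu=1$ and it is $(W_7,\mathcal O(1))$.*
2. *Every member of this list occurs, for each indicated type. Case (d) is realized by the blow-up of $\mathcal Y(5)$ at the origin, and by an extremal ray of a smooth projective fourfold.*
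3. *In case (d), the germ $(Y,o)$ is analytically isomorphic to $(\mathcal Y(5),0)$, and $f$ is the blow-up of $o$.*

With [K], [AW] and [T], this completes the local list of fibres of birational extremal contractions from smooth fourfolds.

We believe that the reduction of the nonnormal case to degree 7 is essentially contained in [F2, §3], and we claim no priority for it. We prove it in the explicit form that we need. The same degree appears in Gross's work on crepant contractions of threefolds [G].

In higher dimensions we prove the following finiteness statement.

**Boundedness Theorem.** *For each $n\ge1$ there are integers $N,M$ with the following property. Let $f:X\to Y$ be a projective morphism with $f_*\mathcal O_X=\mathcal O_Y$, where $X$ is a smooth $n$-fold and $-K_X$ is $f$-ample. Let $y\in Y$ be a closed point. Then sections of $-NK_X$ embed the scheme $f^{-1}(y)$ in $\mathbb P^M$ as a subscheme defined by forms of degree $n+1$, and $Y$ has embedding dimension at most $M$ at $y$. In particular, all these fibres form a bounded family.*

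When $Y$ is a point, this is the boundedness of Fano manifolds [KMM]. Han, Qi and Zhuang [HQZ] bound the fibres in the minimal model programs of one fixed pair of general type. Fan and Wang [FW] prove boundedness up to degeneration, assuming a lower bound on the weighted volume. Zhang [Z] obtains estimates depending only on $n$ when $X$ carries a Kähler–Ricci shrinker. We follow [HQZ] in applying a theorem of Xu and Zhuang to a relative cone. What we add is a lower bound for the volume of that cone depending only on $n$.

## 1. Notations and Preliminaries

**Notation 1.0.** On a polarized variety $(E,L)$ we write $\mathcal F(k)=\mathcal F\otimes L^k$. Put $T_E=\mathcal Hom(\Omega_E,\mathcal O_E)$ and $T^1_E=\mathcal Ext^1(\Omega_E,\mathcal O_E)$. If $E$ has hypersurface singularities, $J\subset\mathcal O_E$ is the Jacobian ideal and $\Sigma$ is the subscheme it defines. If $E$ is a divisor in a smooth variety $X$, we have
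$$0\to T_E\to T_X|_E\to J\otimes\mathcal O_E(E)\to0,\qquad T^1_E\simeq\mathcal O_\Sigma(E).\tag{1}$$

A *del Pezzo threefold* is an integral projective Gorenstein threefold $E$ with an ample $L$ such that $\omega_E\simeq L^{-2}$ and $H^i(E,L^k)=0$ for $i=1,2$ and all $k$. Its degree is $d=L^3$. □

**Theorem 1.1** (Fujita, [F1, Chapter I], [F2]).

1. *Suppose a polarized threefold satisfies $h^0(L)=L^3+3$. Then $L$ embeds it as $\mathbb P^3$, a quadric, a smooth rational normal scroll, or a cone.*
2. *For a del Pezzo threefold, $A=\bigoplus_{k\ge0}H^0(E,L^k)$ is Cohen–Macaulay. For $d=1,2,3,4$, the threefold is respectively a sextic in $\mathbb P(1,1,1,2,3)$, a quartic in $\mathbb P(1,1,1,1,2)$, a cubic, or an intersection of two quadrics, and it avoids the singular points of the ambient space. For $d\ge4$, the ring $A$ has $d+2$ generators of degree one and its relations are generated by quadrics.* □

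**Theorem 1.2** (cf. [Be], [F2]). *For a point contraction put $\sigma=\lambda+\mu$. Then either $\sigma=4$ and $(E,L)=(\mathbb P^3,\mathcal O(1))$, or $\sigma=3$ and $(E,L)$ is a quadric, or $\sigma=2$ and $(E,L)$ is a del Pezzo threefold.*

*Proof.* By relative Kawamata–Viehweg vanishing, $H^i(X,L^t)=0$ for $i>0$ and $t\ge-\lambda$. Since $-E\sim\mu L$, the same holds on $E$. Also $\omega_E\simeq L^{-\sigma}$. If $\sigma=2$, Serre duality gives the remaining vanishings.

Suppose $\sigma\ge3$. The cubic $\chi(t)=\chi(E,L^t)$ satisfies $\chi(0)=1$, $\chi(-1)=0$ and $\chi(t)=-\chi(-\sigma-t)$. Its roots are therefore $-1$, $-\sigma/2$ and $1-\sigma$, and $d\sigma(\sigma-1)=12$ with $d=(L|_E)^3$. So $(\sigma,d)$ is $(3,2)$ or $(4,1)$. In both cases $h^0(E,L)=\chi(1)=d+3$, and Theorem 1.1 applies. □

**Definition 1.3.** For $d\ge4$ let $\widetilde W$ be the scroll $S(1,1,d-2)$, with hyperplane class $H$ and fibre class $F$. It is toric, with homogeneous coordinates
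$$\ell_0,\ell_1\in H^0(F),\qquad m_0,m_1\in H^0(H-F),\qquad w\in H^0(H-(d-2)F).$$
Let $\nu:\widetilde W\to W_d\subset\mathbb P^{d+1}$ be the map onto its image given by
$$q_0=\ell_0m_0,\quad q_1=\ell_0m_1+\ell_1m_0,\quad q_2=\ell_1m_1,\quad p_i=w\ell_0^{d-2-i}\ell_1^i\quad(0\le i\le d-2).$$
It is equivariant for $SL_2$ acting on $\ell$ and $m$ simultaneously.

Put $Q=\{w=0\}\simeq\mathbb P^1\times\mathbb P^1$. Let $\iota$ exchange the factors of $Q$, and let $D\subset Q$ be the diagonal. Then $\nu$ is an isomorphism off $Q$, and it maps $Q$ onto the plane $\Pi=Q/\iota$.

Over $\{q_0\ne0\}$ the scroll has affine coordinates $s=\ell_1/\ell_0$, $r=m_1/m_0$, $x=p_0/q_0$. Put $a=s+r$, $b=sr$, $y=xs$. The coordinate ring of $W_d$ on this chart is
$$\mathbb C[a,b]+x\,\mathbb C[s,r,x]=\mathbb C[a,b,x,y]/(\phi),\qquad \phi=y^2-axy+bx^2.\tag{2}$$
The $SL_2$-translates of the chart cover $\Pi$. So $\mathcal O_{W_d}\subset\nu_*\mathcal O_{\widetilde W}$ consists of the functions whose restriction to $Q$ is $\iota$-invariant, and the conductor is $\mathcal O(-Q)$.

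Define polynomials $h_j(a,b)$ and $z_j(a,b,x,y)$ by the recursion $\xi_{j+1}=a\xi_j-b\xi_{j-1}$, starting from $h_{-1}=0$, $h_0=1$ and from $z_0=x$, $z_1=y$. On $W_d$ we have $h_j=\sum_{i=0}^js^ir^{j-i}$ and $z_j=xs^j$. By induction, in the polynomial ring,
$$yz_j-xz_{j+1}=\phi\,h_{j-1}\qquad(j\ge0).\tag{3}$$
□

**Lemma 1.4.** *Let $W=W_7$.*

1. *$H^1(W,T_W(k))=H^1(W,J(k))=0$ for $k\ge1$.*
2. *Every element of $H^0(\mathcal O_\Sigma)$ is determined by its restriction to the chart (2). There it has the form $c+x\gamma(s)$, with $c\in\mathbb C$ and $\deg\gamma\le3$.*

*Proof.* Put $B_k=kH-Q=(k-1)H+5F$. It is nef for $k\ge1$. Nef line bundles on the toric variety $\widetilde W$ have no higher cohomology.

The partial derivatives of $\phi$ pull back, up to sign, to $x^2s$, $x^2$, $xs(s-r)$ and $x(s-r)$. Since $1$ and $s$ generate $\nu_*\mathcal O_{\widetilde W}$ over $\mathcal O_W$, we get
$$J=\nu_*\big(\mathcal I_D(-Q)\big).$$
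The monomials of bidegree $(k+4,k-1)$ in $(\ell,m)$ are sections of $B_k$, and they span $H^0(D,B_k)=H^0(\mathbb P^1,\mathcal O(2k+3))$. Hence $H^1(J(k))=0$. We also get the exact sequence
$$0\to\mathcal O_D(-Q)\simeq\mathcal O_{\mathbb P^1}(3)\to\mathcal O_\Sigma\to\mathcal O_\Pi\to0 .$$
The sections of its first term are spanned by $x,xs,xs^2,xs^3$. This proves the second assertion.

Derivations of $\mathcal O_W$ lift to the normalization [S] and preserve the conductor. So $T_W$ consists of the vector fields on $\widetilde W$ that are tangent to $Q$ and restrict to an $\iota$-invariant field on $Q$. As $\iota$ exchanges the summands of $T_Q=\mathcal O(2,0)\oplus\mathcal O(0,2)$, we have
$$0\to\nu_*T_{\widetilde W}(-Q)\to T_W\to\nu_*\mathcal O_Q(2,0)\to0 .$$
Here $H^1(\mathcal O_Q(k+2,k))=0$. Twist the Euler sequence
$$0\to\mathcal O^{2}\to\mathcal O(F)^{2}\oplus\mathcal O(H-F)^{2}\oplus\mathcal O(Q)\to T_{\widetilde W}\to0$$
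by $B_k$. All the line bundles become nef, so $H^1(T_{\widetilde W}(B_k))=0$. Hence $H^1(T_W(k))=0$. □

**Theorem 1.5** ([BBF+, §2]). *The equations*
$$q_0p_{i+2}-q_1p_{i+1}+q_2p_i=0\qquad(0\le i\le3),\tag{4}$$
$$p_{i+1}p_j-p_ip_{j+1}=q_0^{4-j}q_2^{\,i}\,h_{j-i-1}(q_1,q_0q_2)\qquad(0\le i<j\le4)\tag{5}$$
*define a normal irreducible fourfold $\mathcal Y(5)\subset\mathbb A^9$, singular only at the origin.* □

A dense subset of $\mathcal Y(5)$ is obtained by taking $q_0,q_1,q_2$ as in Definition 1.3 and
$$p_i=u\,\ell_0^{5-i}\ell_1^i+v\,m_0^{5-i}m_1^i,\qquad uv(\ell_0m_1-\ell_1m_0)^2=-1 .$$
Thus $\mathcal Y(5)$ is stable under the same linear action of $SL_2$ as $W_7$.

The last theorem is used only in §3. For an $m$-dimensional klt singularity $z\in Z$, Li [L] defined
$$\widehat{\operatorname{vol}}(z,Z)=\inf_v A_Z(v)^m\operatorname{vol}(v),\qquad \operatorname{vol}(v)=\lim_{t\to\infty}\frac{\dim\mathcal O_{Z,z}/\{g:v(g)\ge t\}}{t^m/m!}.$$
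Here $v$ runs over the valuations centred at $z$ with finite log discrepancy $A_Z(v)$.

**Theorem 1.6** (Xu–Zhuang). *Fix $m$ and $\varepsilon>0$. The $m$-dimensional klt singularities with $\widehat{\operatorname{vol}}\ge\varepsilon$ have bounded embedding dimension.*

Indeed, each of them degenerates to a K-semistable Fano cone of the same volume [XZ1]. These cones form a bounded family [XZ2], and embedding dimension is upper semicontinuous. □

## 2. Proof of the Main Theorem

### Proof of (1)

As a divisor in $X$, the variety $E$ has hypersurface singularities. By Theorem 1.2 it suffices to assume $\dim\operatorname{Sing}E\ge1$ and to show that we are in case (d).

**Claim 1.** *$E$ is a del Pezzo threefold of degree $d\ge7$.*

*Proof.* By (1), $T^1_E$ restricts to a line bundle of negative degree on any curve in $\operatorname{Sing}E$.

If $E$ is a quadric or has $d\le4$, it is a weighted complete intersection. Then $T^1_E$ is a quotient of a direct sum of positive powers of $L$, a contradiction.

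If $d\ge5$, then $T^1_E$ is a quotient of the normal bundle $\mathcal N$ of $E\subset\mathbb P^{d+1}$. This bundle has rank $d-2$ and determinant $\mathcal O(d)$, so
$$\mathcal N\simeq\textstyle\bigwedge^{d-3}\big(\mathcal N^*(2)\big)\otimes\mathcal O(6-d).$$
Since $E$ is cut out by quadrics, $\mathcal N^*(2)$ is globally generated. For $d\le6$ so is $\mathcal N$, again a contradiction. □

**Claim 2.** *$E$ is not normal.*

*Proof.* Suppose it is. A general hyperplane section $S$ is then a singular normal Gorenstein del Pezzo surface of degree $d\ge7$. It is not a cone over an elliptic curve, since the vertex would have embedding dimension $d$. By [HW] it has Du Val singularities. A weak del Pezzo surface of degree at least 7 has at most one $(-2)$-curve, so $S$ has exactly one singular point, of type $A_1$.

Therefore $E$ is singular along a line $\Gamma$, with generic transversal type $A_1$. The equation of $E$ gives a generically nondegenerate quadratic form $S^2N_{\Gamma/X}\to\mathcal O_\Gamma(E)$. The bundle $N_{\Gamma/X}$ has rank 3 and degree $-K_X\cdot\Gamma-2=-1$. So the discriminant is a nonzero section of a line bundle of degree $2+3E\cdot\Gamma=-1$, which is impossible. □

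**Claim 3.** *$(E,L)\simeq(W_d,\mathcal O(1))$.*

*Proof.* Being Cohen–Macaulay and nonnormal, $E$ is singular along a surface. A general curve section is integral of arithmetic genus one, so it has at most one singular point. Hence the two-dimensional part of $\operatorname{Sing}E$ is a plane $\Pi$.

Let $P\in\Pi$. The embedding dimension of $E$ at $P$ is $4<d+1$, so $E$ is not a cone with vertex $P$. Projection from $P$ gives a nondegenerate threefold in $\mathbb P^d$. Its degree is at least $d-2$ and at most $d-\operatorname{mult}_PE$. Thus $\operatorname{mult}_PE=2$ for every $P\in\Pi$.

Blow up $X$ along $\Pi$. Let $\widetilde E$ be the strict transform of $E$, let $Q$ be its intersection with the exceptional divisor, and let $H$ be the pull-back of $L$. Because the multiplicity is constant along $\Pi$, the map $\widetilde E\to E$ is finite and $Q\to\Pi$ has degree 2. By adjunction,
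$$K_{\widetilde E}=-2H-Q .$$
A general curve section of $\widetilde E$ is integral with $2p_a-2=-H^2\cdot Q=-2$, so it is $\mathbb P^1$. Hence $\widetilde E$ is regular in codimension one, and so normal.

Let $\widetilde S$ be a general surface section, which is normal too. By Mumford's vanishing theorem [Mu], $H^1(-H)=0$ on $\widetilde E$ and on $\widetilde S$. It follows that
$$H^1(\mathcal O_{\widetilde E})\subset H^1(\mathcal O_{\widetilde S})\subset H^1(\mathcal O_{\mathbb P^1})=0,$$
and hence $h^0(\widetilde E,H)=d+3$.

We apply Theorem 1.1. As a divisor in a smooth fourfold, $\widetilde E\subset\mathbb P^{d+2}$ is not a cone. So it is a scroll $S(a_1,a_2,a_3)$ with $a_i\ge1$ and $\sum a_i=d$. From $K_{\widetilde E}=-3H+(d-2)F$ we get $Q\sim H-(d-2)F$. Since $Q$ is effective, the scroll is $S(1,1,d-2)$ and $Q=\{w=0\}$.

Finally, $H^0(E,L)$ is a hyperplane in $H^0(\widetilde E,H)$ whose restriction to $Q$ is a base point free net of $(1,1)$-forms. By dimension, it contains all sections vanishing on $Q$. The net is the annihilator of a tensor of rank two, so after a linear change of $m_0,m_1$ it consists of the symmetric forms. This is Definition 1.3. □

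**Claim 4.** *$d=7$.*

*Proof.* The equation of $E$ lies in $\mathcal I_\Pi^2$. So the conormal bundle of $\Pi$ in $X$ equals its conormal sheaf in $E$, which has basis $x,y$ on the chart (2). The differential of $\nu$ and its transform by $\iota$ give a map of bundles on $Q$,
$$N_{Q/\widetilde E}\oplus\iota^*N_{Q/\widetilde E}\to\nu^*N_{\Pi/X}.$$
On the chart its columns are $(1,s)$ and $(1,r)$. By equivariance, its determinant has divisor exactly $D$.

Since $N_{Q/\widetilde E}=\mathcal O(3-d,1)$, we get $\det N_{\Pi/X}=\mathcal O(5-d)$. On the other hand $\det N_{\Pi/X}=\omega_\Pi\otimes\omega_X^{-1}=\mathcal O(-2)$. So $d=7$. □

This proves (1). □

### Proof of (2)

We use one standard consequence of the base point free theorem. If $-K_X$ is $f$-ample, a divisor that is numerically trivial on $E$ is linearly trivial near $E$. So for type $(1,1)$ it suffices to check that $K_X\equiv E\equiv-L$ on $E$.

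**Case (d).** Let $X_0$ be the blow-up of $\mathcal Y(5)$ at the origin. It is an irreducible fourfold with an action of $SL_2$. Let $E\subset\mathbb P^8$ be the exceptional divisor.

In the chart of $q_0$ put $a=q_1/q_0$, $b=q_2/q_0$, $x=p_0/q_0$, $y=p_1/q_0$. The equations (4) give $p_i/q_0=z_i$. The equation (5) for $(i,j)=(0,1)$, divided by $q_0^2$, gives
$$q_0=z_1^2-z_0z_2=\phi .\tag{6}$$
So this chart is a closed four-dimensional subvariety of $\mathbb A^4_{a,b,x,y}$, hence all of it. In it, $E$ is $\{\phi=0\}$. The translates of the chart cover the points of $E$ with $(q_0,q_1,q_2)\ne0$.

By the quadratic terms of (5), the other points of $E$ lie on a rational normal quintic curve. This curve is the orbit of the point where $p_0$ is the only nonzero coordinate. Near that point use the nine coordinates $p_0$, $\bar p_i=p_i/p_0$, $\bar q_i=q_i/p_0$. The five equations in (4) and (5) with $i=0$, divided by $p_0^2$, have linear parts
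$$\bar q_2,\ -\bar p_2,\ -\bar p_3,\ -\bar p_4,\ -\bar p_5 .$$
So the tangent space has dimension at most 4. Hence $X_0$ is smooth.

Every component of $E$ is an $SL_2$-stable threefold, so it meets the chart of $q_0$. Therefore the Cartier divisor $E$ is integral, and comparison with (2) shows that $E=W_7$. We have $\mathcal O_E(E)=\mathcal O(-1)$, and the conductor formula gives $\nu^*K_E=K_{\widetilde W}+Q=-2H$. So $K_{X_0}\equiv E$ on $E$, and we have a point contraction of type $(1,1)$.

Now compactify $\mathcal Y(5)$ to a projective variety $\overline Y$ that is smooth away from the origin, and let $\overline X$ be its blow-up at the origin. The space $N_1(\widetilde W)$ is spanned by the two rulings of $Q$, and both map to lines of $\Pi$. So all curves in $E$ are numerically proportional. Hence $\overline X\to\overline Y$ is the contraction of a $K$-negative extremal ray.

**Cases (a), (b), and (c) with $d\le4$.** Write $E$ as a complete intersection $\{F_j=0\}$ in its (weighted) projective space. Let $\tau$ be the fibre coordinate on the total space of $\mathcal O(-\mu)$. In that space define
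$$X=\{F_j+\tau G_j=0\},$$
where $G_j$ is a general form of degree $\deg F_j+\mu$. Forms of this degree have no common zero on $E$.

At each of the finitely many singular points of $E$, the Jacobian matrix of $(F_j)$ has corank one, and the extra column $(G_j)$ restores the full rank. So $X$ is smooth along $E=X\cap\{\tau=0\}$. Near $E$ we have $-E\sim\mu L$, and $-K_X\sim\lambda L$ by adjunction. Contract the zero section, normalize the image of $X$, and shrink it. This gives the required contraction.

**Case (c) with $d\ge5$.** We deform the ring $A$ of Theorem 1.1.

**Claim 5.** *$H^2(E,T_E(k))=0$ for $k\ge0$.*

*Proof.* A general hyperplane section $S$ misses $\operatorname{Sing}E$. It is a smooth del Pezzo surface of degree at least 5, so $H^1(T_S)=0$. On a smooth anticanonical curve $C\subset S$, the bundle $T_S|_C$ is an extension of $\mathcal O_C(1)$ by $\mathcal O_C$. Hence $H^1(T_S(k)|_C)=0$ for $k\ge1$, and by induction $H^1(T_S(k))=0$ for $k\ge0$.

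The normal bundle sequence then gives $H^1(T_E(k)|_S)=0$. So $H^2(T_E(k-1))\to H^2(T_E(k))$ is injective for $k\ge0$, and Serre vanishing finishes the proof. □

Let $V$ be $\operatorname{Spec}A$ minus its vertex. It is a $\mathbb G_m$-bundle over $E$ and a local complete intersection. Since $A$ has depth 4, its graded deformation and obstruction spaces are $T^i_A=\operatorname{Ext}^i(\Omega_V,\mathcal O_V)$ for $i=1,2$.

By Claim 5 and $H^2(E,L^k)=0$, the group $H^2(V,T_V)$ vanishes in nonnegative degrees. Also $H^1(V,T^1_V)=0$, because $\operatorname{Sing}E$ is finite. The local-to-global spectral sequence now shows that
$$(T^2_A)_k=0\ \text{ for }k\ge0,\qquad (T^1_A)_1\to H^0(E,T^1_E(1))\ \text{ is surjective}.$$

Choose a class in $(T^1_A)_1$ that generates $T^1_E(1)$ at every singular point. The obstructions to extending it homogeneously lie in $(T^2_A)_k$ for $k\ge2$, so they vanish. Thus the quadrics $F_j$ defining $A$ extend to series
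$$\Phi_j=F_j+\tau F_{j,1}+\tau^2F_{j,2}+\cdots,\qquad\deg F_{j,k}=k+2,$$
and all syzygies of the $F_j$ lift homogeneously.

Set $\tau=1$, and let $B$ be the quotient of the power series ring by the resulting series. Because the syzygies lift, $\operatorname{gr}B=A$. So the blow-up of the closed point of $\operatorname{Spec}B$ has exceptional divisor $E$, with conormal bundle $L$. In its charts the equations $\Phi_j=0$ hold, with $\tau$ defining $E$. By the choice of $(F_{j,1})$, the blow-up is regular along $E$.

Hence $B$ is a normal isolated singularity. By [A, Theorem 3.8] it is the completed local ring of a variety $Y$ at a point $o$. The blow-up of $o$ is the required contraction. □

### Proof of (3)

Let $X\to Y$ be any contraction in case (d). Identify its exceptional divisor, and that of $X_0$, with $W=W_7$. Identify both conormal bundles with $L$. We denote the thickenings of $W$ by $kE\subset X$ and $kE_0\subset X_0$.

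**Claim 6.** *The schemes $2E$ and $2E_0$ are isomorphic.*

*Proof.* They are square-zero extensions of $\mathcal O_W$ by $L$, with classes $e,e_0\in\operatorname{Ext}^1(\Omega_W,L)$. By Lemma 1.4, this group injects into $H^0(T^1_W(1))$. By (1), both classes generate the sheaf $T^1_W(1)\simeq\mathcal O_\Sigma$. So Lemma 1.4 gives
$$e=c\,(1+x\gamma(s))\,e_0,\qquad c\ne0,\quad\deg\gamma\le3 .$$
Rescaling the identification of the conormal bundle with $L$, we may assume $c=1$.

Let $g(s)=\sum_{j=0}^4g_js^j$. The substitution
$$m_1\mapsto m_1+w\sum_j g_j\ell_0^{4-j}\ell_1^j$$
preserves the span of the $q_i$ and $p_i$. So it defines an automorphism $\alpha_g$ of $(W,L)$, which fixes the section $q_0$. On the chart it fixes $s,x$ and sends $r$ to $r+xg(s)$. It lifts to the endomorphism of $\mathbb C[a,b,x,y]$ that fixes $x,y$ and sends
$$a\mapsto a+\sum_j g_jz_j,\qquad b\mapsto b+\sum_j g_jz_{j+1}.$$
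By (3), this endomorphism sends $\phi$ to
$$\phi-x\sum_j g_j(yz_j-xz_{j+1})=\Big(1-x\sum_j g_jh_{j-1}\Big)\phi .$$

By (6), the class $e_0$ is represented on the chart by the homomorphism $\phi\mapsto q_0$. Modulo $J$ we have $xh_{j-1}\equiv jxs^{j-1}$, since $r=s$ on $D$. So transporting the extension $2E_0$ by $\alpha_g$ changes its class to
$$(1-xg'(s))\,e_0 .$$
Choose $g$ with $g'=-\gamma$. The transported class is then $e$. □

Claim 6 gives a morphism $2E\to X_0$. Since $X_0$ is smooth, the obstruction to extending a morphism $kE\to X_0$ to $(k+1)E$ lies in $H^1(W,T_{X_0}|_W(k))$. By (1), this group lies between $H^1(T_W(k))$ and $H^1(J(k-1))$. Both vanish for $k\ge2$ by Lemma 1.4.

We obtain a morphism between the formal completions of $X$ and $X_0$ along $W$. It is an isomorphism on $W$ and on the conormal bundles, hence on all graded pieces. So it is an isomorphism.

The theorem on formal functions gives $\widehat{\mathcal O}_{Y,o}\simeq\widehat{\mathcal O}_{\mathcal Y(5),0}$, and the germs are analytically isomorphic by [A]. By Grothendieck's existence theorem, $X$ and $X_0$ become isomorphic over this complete local ring. So $f$ is the blow-up of $o$. □

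## 3. Proof of the Boundedness Theorem

We may assume that $Y$ is affine. Put $R_m=H^0(X,-mK_X)$ and $R=\bigoplus_{m\ge0}R_m$.

By the relative effective base point free theorem ([Ko], [Fj]), $-N_0K_X$ is globally generated for some $N_0$ depending only on $n$. Also
$$H^i(X,-mK_X)=0\qquad(i>0,\ m\ge0).\tag{7}$$
By Castelnuovo–Mumford regularity, $R_{N_0}\otimes R_m\to R_{m+N_0}$ is surjective for $m\ge nN_0$. Put $N=nN_0$. Then $R_N$ generates the $R_0$-algebra $\bigoplus_kR_{kN}$, and $-NK_X$ is very ample over $Y$.

Let $Z=\operatorname{Spec}R$, and let $z\in Z$ be the point with ideal $\mathfrak n=\mathfrak m_y\oplus R_{>0}$. The total space $\widetilde Z$ of $K_X$ is smooth with trivial canonical bundle, and $\widetilde Z\to Z$ is proper and birational. So $Z$ is canonical and $\widetilde Z$ is a crepant resolution.

**Claim.** $\widehat{\operatorname{vol}}(z,Z)\ge(N+1)^{-(n+1)}$.

*Proof.* Let $v$ be a valuation centred at $z$ with finite log discrepancy $A(v)$, which is the same on $Z$ and on $\widetilde Z$. Choose a closed point $x$ in the closure of its centre on $\widetilde Z$. This point lies on the zero section. On a smooth variety $\operatorname{lct}_x(g)\ge1/\operatorname{ord}_xg$. As in [L], this gives the Izumi inequality
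$$v(g)\le A(v)\operatorname{ord}_xg\qquad(0\ne g\in\mathcal O_{\widetilde Z,x}).$$

Choose $s_0,\dots,s_n\in R_N$ such that $s_0$ generates $-NK_X$ at $x$ and the $x_i=s_i/s_0$ are local coordinates on $X$ centred at $x$. Let $\tau$ be a fibre coordinate on $\widetilde Z$. As a function on $\widetilde Z$, the monomial $s_0^{\alpha_0}\cdots s_n^{\alpha_n}$ is a unit times
$$\tau^{N(\alpha_0+\dots+\alpha_n)}x_1^{\alpha_1}\cdots x_n^{\alpha_n}.$$
These leading terms are pairwise distinct. So every nonzero polynomial $g$ of degree at most $k$ in the $s_i$ has $\operatorname{ord}_xg\le(N+1)k$. Therefore
$$\dim\mathcal O_{Z,z}/\{g:v(g)>(N+1)kA(v)\}\ge\binom{k+n+1}{n+1}.$$
Letting $k\to\infty$, we get $A(v)^{n+1}\operatorname{vol}(v)\ge(N+1)^{-(n+1)}$. □

By Theorem 1.6, $\dim\mathfrak n/\mathfrak n^2\le e$ for some $e$ depending only on $n$. The degree zero part of this space is $\mathfrak m_y/\mathfrak m_y^2$, so $Y$ has embedding dimension at most $e$ at $y$. Moreover, $R/\mathfrak m_yR$ is generated by at most $e$ homogeneous elements of positive degree. So
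$$\dim R_N/\mathfrak m_yR_N\le M:=\binom{N+e}{e}.$$

After shrinking $Y$, choose $M+1$ generators of $R_N$. They embed $X$ in $\mathbb P^M_Y$. Let $\mathcal I$ be its ideal sheaf.

Since $R_N$ generates $\bigoplus_kR_{kN}$, we have $H^1(\mathcal I(n))=0$. For $2\le i\le n+1$ we have $H^i(\mathcal I(n+1-i))=0$ by (7). For $i>n+1$ the same vanishing holds because $\dim X=n$. Thus $\mathcal I$ is $(n+1)$-regular, and $\mathcal I(n+1)$ is globally generated.

So $f^{-1}(y)\subset\mathbb P^M$ is defined by a linear space of forms of degree $n+1$. These spaces are parametrized by finitely many Grassmannians. □

**Remarks and Examples.**

1. If $E$ has Picard number one, the compactification used in case (d) realizes it on an extremal ray of a smooth projective fourfold. For the other threefolds in the list, our existence statement is local over $Y$.

2. Takagi asks at the end of [T] whether every quadric bundle $E\to C$ is an exceptional divisor. Formula (1) answers this locally over $C$: it is one if and only if no fibre contains a curve of $\operatorname{Sing}E$. The condition is necessary because $T^1_E$ is a quotient of $\mathcal O(2)$. Conversely, write $E=\{Q_t=0\}$ and take a general cubic form $G$. Under the condition, the blow-up of $\{Q_t+G=0\}\subset\mathbb A^4\times C$ along $0\times C$ is smooth near a given fibre. For example, $x^2+y^2+t^2(z^2+w^2)=0$ does not occur.

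3. Beauville characterized minimal nilpotent orbit closures, among isolated symplectic singularities, by the smoothness of the projective tangent cone. The singularity $\mathcal Y(5)$ is not such a closure (see [BBF+] for both facts). So smoothness of the blow-up does not suffice for that characterization.

**Question.** Is there a Fano fourfold with an extremal contraction of type (d)?
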